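\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\vol}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Supercritical Stochastic Heat Equation Driven by Fractional Noise
and Stable Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the heat equation on $\R^d$, in the It\^o-Skorohod sense, with a
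multiplicative Gaussian noise that is white in space and fractional in time
with Hurst parameter $H>\frac12$. The terms of its chaos expansion exist only
when $d<4H$. We determine what happens when $d>4H$. The noise is mollified at
scale $\eps$ and multiplied by a coupling constant $\beta$. There is a sharp
transition from the deterministic heat flow to extinction at
$\beta^2\sim c\,\eps^{d-4H}|\log\eps|^{1-2H}$, where $c$ is given by a
variational problem. At the transition the solution converges to that of the
heat equation with multiplicative $\alpha$-stable space-time white noise, where
$\alpha$ is the positive root of $d\alpha^2=(d+2)\,[\,2(1-H)\alpha+2H-1\,]$. No
choice of $\beta$ produces any other limit.
\end{abstract}

\section{Introduction}

Let $\dot W^H$ be the centered Gaussian noise on $\R_+\times\R^d$ with
covariance $\phi(t-s)\delta_0(x-y)$, where $\phi(t)=H(2H-1)|t|^{2H-2}$ and
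$\frac12<H<1$. Our subject is the equation
\begin{equation}
\frac{\partial u}{\partial t}=\frac12\Delta u+\beta\,u\diamond\dot W^H ,
\label{she}
\end{equation}
where $\diamond$ is the Wick product, $\beta>0$, and the initial condition $u_0$
belongs to $C_b(\R^d)$. Hu and Nualart \cite{HN} asked for which $H$ and $d$ this
equation defines a random field. They expressed the norms of its chaos terms
through the moments of the weighted intersection local time
\begin{equation}
\int_0^t\int_0^t\phi(s-r)\,\delta_0(B_s-B'_r)\,dsdr \label{ilt}
\end{equation}
of two independent Brownian motions, and proved that these moments are finite
for $d<4H$. This gave a square integrable solution for $d=1$, and for $d=2$ in
small time. If $d\ge4H$, the mean of (\ref{ilt}) is infinite, and even the first
chaos term does not exist.

The range $d<4H$ and its analogues for other covariances have been much studied
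since then. See \cite{HHNT,CHSX,CDOT} for moments and blow-up times,
\cite{QRV,LSWZ} for solutions that are only integrable, and \cite{RSW,SWW} for
approximations by discrete polymers. Outside the subcritical range one has to
mollify the noise and let $\beta$ tend to zero, and most of what is known
concerns noises with short memory. For $H=\frac12$ and $d=2$, a critical tuning
of $\beta$ yields the stochastic heat flow of Caravenna, Sun and Zygouras
\cite{CSZ}; see also Tsai \cite{Ts}. For $d\ge3$, a small coupling gives a
deterministic large scale limit with Gaussian fluctuations \cite{MSZ,GRZ}, and
for noise that is white in time a large coupling gives extinction \cite{MSZ}. We
know of no earlier construction of a random limit for (\ref{she}) when $d>4H$.

In this paper we find all the limits of (\ref{she}) in the supercritical range
$d>4H$. Fix a smooth even probability density $\rho$ supported in the unit ball,
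set $\rho_\eps(x)=\eps^{-d}\rho(x/\eps)$, and let $u^{\eps,\beta}$ solve
\begin{equation}
\frac{\partial u}{\partial t}=\frac12\Delta u
+\beta\,u\diamond(\rho_\eps*\dot W^H), \label{moll}
\end{equation}
the convolution being in space. Let $\alpha$ be the positive root of
\begin{equation}
d\alpha^2=(d+2)\,\big[\,2(1-H)\alpha+2H-1\,\big]. \label{alpha}
\end{equation}
Comparing the two sides at $1$ and at $1+\frac2d$ shows that
$1<\alpha<1+\frac2d$. With the constant $\kappa$ of the inequality (\ref{kappa})
below, set
\begin{equation}
\lambda_c=\frac{(\alpha^2/(d+2))^{2H-1}}{\kappa\,(H(\alpha-1))^{2H}},\qquad
\beta_c(\eps)^2=\lambda_c\,\eps^{d-4H}\,(2|\log\eps|)^{1-2H}. \label{crit}
\end{equation}
We write $p_t$ for the heat kernel. Our main result, Theorem \ref{main}, gives
the following as $\eps\downarrow0$.

\begin{itemize}
\item[i)] If $\limsup\beta_\eps/\beta_c(\eps)<1$, then
$u^{\eps,\beta_\eps}_{t,x}\to p_tu_0(x)$ in $L^1$. If
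$\liminf\beta_\eps/\beta_c(\eps)>1$, then $u^{\eps,\beta_\eps}_{t,x}\to0$ in
probability for all $t>0$. The latter holds in particular for every fixed $\beta$.

\item[ii)] For every $\sigma>0$ there are constants $\beta_\eps\sim\beta_c(\eps)$
such that the finite-dimensional distributions of $u^{\eps,\beta_\eps}$ converge
to those of the solution of
\begin{equation}
\frac{\partial U}{\partial t}=\frac12\Delta U+\sigma\,U\xi,\qquad U_{0,\cdot}=u_0,
\label{stable}
\end{equation}
where $\xi$ is a centered $\alpha$-stable space-time white noise with positive
jumps.

\item[iii)] Whatever the choice of $\beta_\eps$, every sequence $\eps\downarrow0$
has a subsequence along which $u^{\eps,\beta_\eps}$ converges to one of these
limits.
\end{itemize}

Thus a Gaussian noise with long memory turns into a pure jump noise with no
memory. The family of limits does not depend on $\rho$.

The mechanism is the following. In microscopic units the time horizon is of order
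$N=\eps^{-2}$ and the squared coupling is $g=\beta^2\eps^{4H-d}$. A Brownian path
occasionally stays in a bounded region for a time of order $\log N$. The noise it
collects there has variance of order $g(\log N)^{2H}$. If $g$ is of order
$(\log N)^{1-2H}$, a favorable region can therefore multiply the weight of the
paths by a power of $N$. There are about $N^{1+d/2}$ regions within reach, and
each is visited with probability about $N^{-d/2}$. The transition occurs when the
best regions have weight $N^{d/2}$, and these regions become the atoms of $\xi$.

Second moments do not locate the transition. For $u_0=1$, confining two paths to a
small ball gives $E[(u^{\eps,\beta}_{1,x})^2]\ge\exp(cgN^{2H}-CN)$. This diverges
as soon as $\beta^2\gg\eps^{d-2}$, far below $\beta_c^2$.

Equation (\ref{stable}) was obtained by Berger and Lacoin \cite{BL1} as a limit of
polymers whose environment is independent and already heavy-tailed. It is solved
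in \cite{BL2,BCL}. It is also known that large sums of exponentials of
light-tailed variables can have stable limits \cite{BBM}, and so can spatial sums
in the parabolic Anderson model with an independent static potential
\cite{GS,BMR}. In our problem both the power tail and the independence have to be
proved. We obtain the tail by combining a large deviation estimate with Ehrhard's
inequality \cite{Eh}. For the independence we use the fact that the entropy
$E[u\log u]$ is a convex function of the covariance of the noise. This is
equivalent to the concavity of mutual information in Gaussian channels
\cite{La,PP,KM}. The stationary covariance is nearly an average of covariances
that are independent from cell to cell, and convexity converts this into an
approximation in $L^1$. The only pair with $\frac12<H<1$ and $d\ge4H$ that we do
not cover is $d=3$, $H=\frac34$.

Section 2 collects the facts we need on the two equations and on the entropy. In
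Section 3 we estimate the mollified version of (\ref{ilt}) when one path is
frozen. Section 4 gives the tail of the weight of one space-time cell. In Section
5 we prove the convergence for a noise made of independent cells, and in Section 6
we return to Equation (\ref{moll}).

\section{Preliminaries}

We always assume $\frac12<H<1$ and $d>4H$, so that $d\ge3$. Set $R=\rho*\rho$.
The constants $c,C>0$ may change from line to line and do not depend on $\eps$.

Equation (\ref{moll}) has a unique square integrable mild solution, namely
\[
u^{\eps,\beta}_{t,x}=E^B\Big[u_0(x+B_t)
\exp\Big(\beta W^H(h)-\frac{\beta^2}2E\big[W^H(h)^2\big]\Big)\Big].
\]
Here $h(s,y)=\one_{[0,t]}(s)\rho_\eps(x+B_{t-s}-y)$, and $E^B$ is the expectation
over a standard Brownian motion. Indeed, expanding the exponential in Wiener chaos
gives the kernels obtained by iterating the equation; see \cite[Sections 4 and
5]{HN}.

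We rewrite this formula in microscopic units. Let $\X$ be the set of pairs $(J,y)$,
where $J=[a,a+l]$ is an interval and $y\in\R^d$. Equip it with the measure
$c_Hl^{2H-4}\,da\,dl\,dy$, where $c_H=H(2H-1)(2-2H)(3-2H)$. We write
$\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the inner product and the norm of
$L^2(\X)$. Since $\phi(s)=c_H\int_0^\infty(l-|s|)_+l^{2H-4}dl$, the nonnegative
functions $\psi_{s,x}(J,y)=\one_J(s)\rho(x-y)$ satisfy
\[
\int_\X\psi_{s,x}\,\psi_{r,x'}=\phi(s-r)R(x-x').
\]
Write $\phi=\phi_\tau^\le+\phi_\tau^>$ for the contributions of $|J|\le\tau$ and
$|J|>\tau$. The function $\phi^>_\tau(s)=\tau^{2H-2}\phi_1^>(s/\tau)$ is
continuous, and
\begin{equation}
\int_\R\phi^\le_\tau(s)\,ds=C\tau^{2H-1},\qquad
\phi_\tau^>(s)\le\min\big(\phi(s),C\tau^{2H-2}\big). \label{split}
\end{equation}
Let $W$ be a white noise on $\X$, and $\cW(h)=\exp(W(h)-\frac12|h|^2)$. For a path
$B$ and a bounded set $S$ of times, put
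\[
N=\eps^{-2},\qquad \ell=\log N,\qquad g=\beta^2\eps^{4H-d},\qquad
Y_S=\sqrt g\int_S\psi_{s,B_s}\,ds .
\]
A prime will refer to a second path $B'$. Note that $|Y_I|^2\le gR(0)|I|^{2H}$ for
every interval $I$. By Brownian scaling and time reversal, $u^{\eps,\beta}_{t,x}$
has the same law, jointly in $(t,x,u_0)$, as
\begin{equation}
Z=E^B\big[u_0(\eps B_0)\,\cW(Y_{[-Nt,0]})\big], \label{Z}
\end{equation}
where $B$ now starts from $x/\eps$ at time $-Nt$. The value $\beta=\beta_c(\eps)$
corresponds to $g=\lambda_c\ell^{1-2H}$.

We use two elementary facts. The first is the Cameron-Martin formula
$E[\cW(h)F(W)]=E[F(W+h)]$. The second is monotonicity in the coupling: if $\mu$ is
a finite measure on paths and $f$ is convex, then
\begin{equation}
E f\Big(\int\cW(Y_S)\,d\mu\Big)\quad\text{is nondecreasing in }g. \label{order}
\end{equation}
To see this, write the noise for the larger coupling as a sum of two independent
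noises and apply Jensen's inequality. The same holds for $\one_AY_S$ with
$A\subset\X$.

\medskip
Let $\kappa$ be the smallest constant such that
\begin{equation}
\int_I\int_I\phi(s-r)\int_{\R^d}(R*f_s^2)f_r^2\,dx\,dsdr
\le\kappa\Big(\frac12\int_I\|\nabla f_s\|_2^2\,ds\Big)^{2H} \label{kappa}
\end{equation}
for all bounded intervals $I$ and all step functions
$s\mapsto f_s\in C_c^\infty(\R^d)$ with $\|f_s\|_2=1$. Both sides scale in the same
way under dilations of time. Variational problems of this type appear in
\cite{CHSX}. Clearly $\kappa>0$. By the Hardy-Littlewood inequality, the left side
is at most $C(\int_I\|\rho*f_s^2\|_2^{1/H}ds)^{2H}$. Since $d/(d-2H)<2$, the
inequalities of Young and Gagliardo-Nirenberg give
\[
\|\rho*f_s^2\|_2\le C\|f_s\|^2_{2d/(d-2H)}\le C\|\nabla f_s\|_2^{2H}.
\]
Hence $\kappa<\infty$.

\medskip
We turn to Equation (\ref{stable}). Take a Poisson process of points $(s,y,z)$ in
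$\R\times\R^d\times(0,\infty)$ with intensity $\alpha z^{-1-\alpha}\,dsdydz$. The
noise $\xi$ is the limit, as $\eta\downarrow0$, of the centered measures
\[
\xi^\eta=\sum z\one_{\{z>\eta\}}\delta_{(s,y)}
-\frac{\alpha}{\alpha-1}\eta^{1-\alpha}\,dsdy.
\]
Set $U_0^\eta=p_tu_0(x)$ and, with $(s_0,y_0)=(t,x)$,
\[
U_k^\eta=\int_{t>s_1>\dots>s_k>0}p_{s_k}u_0(y_k)
\prod_{j=1}^kp_{s_{j-1}-s_j}(y_{j-1}-y_j)\,\xi^\eta(ds_j,dy_j).
\]
The series $\sum_k\sigma^kU_k^\eta$ converges absolutely in $L^1$. We use the
following result of \cite{BL2,BCL}. \emph{If $1<\alpha<1+\frac2d$, the sum of this
series converges in $L^1$ as $\eta\downarrow0$. Its limit $U^\sigma_{t,x}$ is the
mild solution of (\ref{stable}), and is nonnegative if $u_0$ is.} For $t>0$ we set
$U^0_{t,x}=p_tu_0(x)$ and $U^\infty_{t,x}=0$.

\begin{lemma}\label{ends}
For $t>0$, $U^\sigma_{t,x}\to U^0_{t,x}$ in $L^1$ as $\sigma\to0$, and
$U^\sigma_{t,x}\to0$ in probability as $\sigma\to\infty$.
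\end{lemma}

\begin{proof}
Multiplying $\xi$ by $\sigma$ amounts to multiplying the intensity by
$\sigma^\alpha$. Give the points independent uniform labels in $[0,1]$. For
$\sigma\le1$, $U_{t,x}^\sigma$ has the law of the conditional expectation of
$U_{t,x}^1$ given the points with label at most $\sigma^\alpha$. Backward
martingale convergence and the zero-one law give the first claim.

For the second claim we may take $u_0=1$. Let $n$ be the number of points with
$0<s<t$, $|y-x|<r$ and $\sigma z>1$. It is a Poisson variable with mean of order
$\sigma^\alpha$. By the Mecke formula, under the measure $U^\sigma_{t,x}dP$ the
points with $\sigma z>1$ form the original process together with additional
points. These arrive at rate $\sigma^\alpha\alpha/(\alpha-1)$ along an independent
path $s\mapsto x+B_{t-s}$, as in \cite{BL2}. By Chebyshev's inequality, the event
$\mathcal A=\{n>En+\frac t2\sigma^\alpha\}$ satisfies $P(\mathcal A)\to0$ and
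\[
\limsup_{\sigma\to\infty}E[U^\sigma_{t,x};\mathcal A^c]
\le P\big(\sup\nolimits_{s\le t}|B_s|\ge r\big).
\]
Now let $r\to\infty$.
\end{proof}

\medskip
Finally, let $\mu$ be a probability measure on paths and let $Y$ be a bounded
function of the path with values in $L^2(\X)$. For a measurable function
$f:\X\to[0,\infty)$ with finitely many values, set
\[
Z(f)=\int\cW(\sqrt f\,Y)\,d\mu,\qquad D(f)=E[Z(f)\log Z(f)]\ge0 .
\]

\begin{lemma}\label{entropy}
\begin{itemize}
\item[(i)] $D$ is nondecreasing and convex in $f$.
\item[(ii)] For $A\subset\X$ we have
$\big(E|Z(1)-Z(\one_A)|\big)^2\le2\big(D(1)-D(\one_A)\big)$.
\item[(iii)] $D(f)\le\int\log\big(\int e^{\langle fY,Y'\rangle}\mu(dB')\big)\mu(dB)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is due to Lamarca \cite{La} and to Payar\'o and Palomar \cite{PP}. We
recall the computation. Let $f=t_i$ on the $i$th set of a finite partition of $\X$,
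and let $Y_i$ be the restriction of $Y$ to that set. On that set, replace
$\sqrt{t_i}\,W$ by the value at time $t_i$ of a cylindrical Brownian motion, these
motions being independent. Let $d\nu=Z^{-1}\cW\,d\mu$, $\bar Y_i=\int Y_i\,d\nu$
and $K_i=\langle Y_i-\bar Y_i,Y_i'-\bar Y_i\rangle$. Both $Z$ and $Z\bar Y_i$ are
martingales in each variable $t_j$. Apply It\^o's formula to $Z\log Z$, and then to
$|Z\bar Y_i|^2/Z$. Since $Y$ is bounded we may take expectations, and we get
\[
\partial_iD=\frac12E\big[Z|\bar Y_i|^2\big],\qquad
\partial_i\partial_jD=\frac12E\Big[Z\iint K_iK_j\,d\nu\,d\nu\Big].
\]
The first expression is nonnegative and the second is a Gram matrix.

The variable $Z(\one_A)$ is the conditional expectation of $Z(1)$ given the noise in
$A$. So $D(1)-D(\one_A)=E[Z(1)\log(Z(1)/Z(\one_A))]$, and (ii) is Pinsker's
inequality. For (iii), the Cameron-Martin formula gives
\[
D(f)=\int E\log\Big(\int e^{\langle fY,Y'\rangle}\cW(\sqrt fY')\,\mu(dB')\Big)\mu(dB),
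\]
and we apply Jensen's inequality.
\end{proof}

\section{Weighted intersection local times with one path frozen}

From now on $N$ is large, and we use the scales
\[
m=\lceil\ell^3\rceil,\qquad G=e^{\sqrt\ell},\qquad L=mG,\qquad b=m\ell\sqrt L .
\]
All of them are $N^{o(1)}$, and $G$ exceeds every power of $\ell$. Put
$\bar g=2\lambda_c\ell^{1-2H}$. A path $B$ and a set of times $S$ generate the
potential
\[
V_S(r,x)=\bar g\int_S\phi(r-s)R(x-B_s)\,ds .
\]
Let $V_S^>$ be defined in the same way with $\phi_G^>$ in place of $\phi$. If
$g\le\bar g$, then for every $A\subset\X$,
\begin{equation}
0\le\langle\one_AY_S,Y'_I\rangle\le\int_IV_S(r,B'_r)\,dr. \label{dom}
\end{equation}
For $A=\{|J|>G\}$ we may replace $V_S$ by $V_S^>$. We measure a potential $V\ge0$
by its Kato norm
\[
\|V\|_K=\sup_{t,x}\int_\R\int_{\R^d}p_{|r-t|}(x-y)V(r,y)\,dydr .
\]
The next lemma is a form of Khasminskii's lemma.

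\begin{lemma}\label{khas}
Let $\|V\|_K\le\frac12$, and let $p^V(x,y)$ be the Feynman-Kac kernel with weight
$\exp\int_IV(r,B'_r)dr$ on an interval $I$ of length $\tau$. Then
\[
\int p^V(x,y)\,dy\le2,\qquad p^V(x,y)-p_\tau(x-y)\le C\|V\|_K\,\tau^{-d/2}.
\]
If $V$ vanishes at times within distance $G$ of the endpoints of $I$, then also
$p^V(x,y)-p_\tau(x-y)\le2G^{-d}\|V\|_{L^1}$.
\end{lemma}

\begin{proof}
Expand the exponential. The term of order $n$ is a time-ordered integral of $n$
factors $V$ and $n+1$ heat kernels, and its integral in $y$ is at most
$\|V\|_K^n$. One of the time increments is at least $\tau/(n+1)$. Bounding that
kernel by its maximum and integrating on either side of it, we see that the term is
at most $(n+1)^{1+d/2}\tau^{-d/2}\|V\|_K^n$. Under the last assumption the first and
last kernels are at most $G^{-d/2}$, so the term is at most
$G^{-d}\|V\|_{L^1}\|V\|_K^{n-1}$.
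\end{proof}

\medskip
Given an interval $I$, we cut it into consecutive \emph{slots} of length $\ell$. The
last slot may be shorter.

\begin{proposition}\label{kato}
Let $\eta,M>0$. There exist $c>0$ and an integer $k$ such that the following holds
for large $N$, where $B$ is a Brownian motion on an interval $I$.
\begin{itemize}
\item[(i)] If $|I|\le L$, then $P(\|V_I\|_K>\eta)\le N^{-c}$.
\item[(ii)] If $|I|\le L$, then with probability at least $1-N^{-M}$ there is a union
$S$ of at most $k$ slots such that $\|V_{I\setminus S}\|_K\le\eta$.
\item[(iii)] If $|I|\le N^2$, then $P(\|V_I^>\|_K>G^{-c})\le N^{-M}$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $d>4H$, we can choose $\theta$ with $2H-1<\theta<\min(1,\frac d2-1)$. Set
\[
\Gamma(S)=\sup_x\int_S(1+|B_s-x|)^{-2\theta}ds.
\]
We have $p_u*R(x)\le C(1+|x|)^{-2\theta}(1+u)^{\theta-d/2}$. Since
$\frac d2-\theta>1$, we also have, for $0<\gamma<1$,
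\[
\int_\R|r-s|^{-\gamma}(1+|r-t|)^{\theta-d/2}dr\le C|t-s|^{-\gamma}.
\]
So if $V$ is defined like $V_S$ with the kernel $|r-s|^{-\gamma}$, then
\begin{equation}
\|V\|_K\le C\bar g\,\sup_t\sum_{n\in\mathbb Z}(2^n\ell)^{-\gamma}\,
\Gamma\big(S\cap[t-2^n\ell,t+2^n\ell]\big). \label{dyadic}
\end{equation}

We claim that for every integer $n\ge1$ and every interval $I'$ with $|I'|\ge1$,
\begin{equation}
P\big(\Gamma(I')\ge Cn^\theta|I'|^{1-\theta}\big)\le C(n|I'|)^{d/2}e^{-n}.
\label{gammatail}
\end{equation}
Put $\tau=|I'|/n$. We have
$\sup_xE\int_0^\tau|B_s-x|^{-2\theta}ds\le C\tau^{1-\theta}$. Khasminskii's lemma
and the Markov property then give, for each $x$,
\[
E\exp\Big(c\tau^{\theta-1}\int_{I'}(1+|B_s-x|)^{-2\theta}ds\Big)\le2^n.
\]
Outside an event of probability $Ce^{-n}$, the path stays during $I'$ in a cube of
side $C\sqrt{n|I'|}$ around its initial position. Up to a constant factor, the
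supremum over $x$ can then be restricted to a unit lattice in that cube. A union
bound proves (\ref{gammatail}).

Take for $n$ a large multiple of $\ell$, and sum over the intervals with integer
endpoints. Since also $\Gamma(I')\le|I'|$, we obtain, with probability at least
$1-N^{-M-1}$,
\begin{equation}
\Gamma(I')\le\min\big(|I'|,\,C\ell^\theta|I'|^{1-\theta}\big)
\quad\text{for all intervals }I'\subset I. \label{regular}
\end{equation}
Fix $\gamma\in(1-\theta,2-2H)$. By (\ref{split}),
$\phi_G^>(s)\le CG^{\gamma+2H-2}|s|^{-\gamma}$. Therefore (\ref{dyadic}) and
(\ref{regular}) give $\|V_I^>\|_K\le C(\ell/G)^{2-2H-\gamma}$, which proves (iii).

Call a slot $I'$ bad if $\Gamma(I')>\delta\ell$, and let $S$ be the union of the bad
slots. Under (\ref{regular}), the bound (\ref{dyadic}) with $\gamma=2-2H$ gives
\[
\|V_{I\setminus S}\|_K\le C\sum_{n\in\mathbb Z}2^{n(2H-2)}
\min\big(2^n,\,2^{n(1-\theta)},\,\delta(1+2^n)\big).
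\]
By dominated convergence, this is at most $\eta$ if $\delta$ is small. By
(\ref{gammatail}), with $n$ a small multiple of $\ell$, a slot is bad with
probability at most $N^{-c(\delta)}$. These events are independent, and there are
$N^{o(1)}$ slots. This proves (i) and (ii).
\end{proof}

\section{The weight of a cell}

A \emph{cell} is a set $Q=[t_Q,t_Q+L)\times\Box_Q$, where $\Box_Q=x_Q+[0,b)^d$. Put
$I_Q=[t_Q+G,t_Q+L-G]$. The \emph{core} of $Q$ is
\[
A_Q=\big\{(J,y):\ |J|\le G,\ J\subset[t_Q+2G,\,t_Q+L-2G],\
\mathrm{dist}(y,\Box_Q^c)\ge b/m\big\},
\]
and $Y^Q=\one_{A_Q}Y_{I_Q}$. Disjoint cells have disjoint cores. Let $\bM_Q$ be the
law of a Brownian motion on $I_Q$ started from Lebesgue measure, restricted to the
paths that stay in $\Box_Q$. Its mass is at most $b^d$. We call a path \emph{thin}
if $\|V_{I_Q}\|_K\le\frac12$, and \emph{thick} otherwise. This notion does not
depend on $g$. The weight of the cell, its rescaled weight and its macroscopic
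volume are
\[
w_Q=\int_{\rm thick}\cW(Y^Q)\,d\bM_Q,\qquad z_Q=N^{-d/2}w_Q,\qquad
\vol=Lb^dN^{-1-d/2}.
\]
In this section we mostly drop the index $Q$. We define the \emph{effective
coupling} by
\begin{equation}
\sigma_\eps(\beta)=\Big(\frac{\alpha-1}{\vol}\,E(z-1)_+\Big)^{1/\alpha}.
\label{sigma}
\end{equation}
It is continuous in $\beta$, and it is nondecreasing by (\ref{order}).

Throughout this section we assume that $g\ell^{2H-1}\to\lambda\in(0,2\lambda_c)$.
For $a,x\ge0$ and $v\in\R$ define
\[
\cE(a)=\Big(\frac{a^2}{\lambda\kappa}\Big)^{\frac1{2H}},\quad
\Psi(v)=\sup_{a\ge0}\Big(va-\frac{a^2}2-\cE(a)\Big),\quad
\cI(x)=\frac12\Psi^{-1}(x)^2-x .
\]
The function $\cE$ is convex, and $\Psi$ is an increasing bijection of $[0,\infty)$.
If $v>0$ and $x=\Psi(v)$, the supremum is attained at the solution of
$v=a+\cE'(a)$, and
\begin{equation}
\cI(x)=\min_{a'\ge0}\Big(\cE(a')+\frac{(v-a')^2}2\Big),\qquad
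\cI'(x)=\frac va-1=\frac{\cE'(a)}a. \label{rate}
\end{equation}
The last ratio is proportional to $a^{1/H-2}$, which decreases because
$H>\frac12$. So $\cI$ is concave, and it increases strictly from $0$ to $\infty$.
Moreover, $\cI(\frac d2)$ is continuous and strictly decreasing in $\lambda$.

Let $\lambda=\lambda_c$, $v=\sqrt{d+2}$ and $a=v/\alpha$. Formula (\ref{crit}) says
that $\cE(a)=H(\alpha-1)a^2$, that is, $v=a+\cE'(a)$. Then
$\Psi(v)=a^2(\alpha-\frac12-H(\alpha-1))=\frac d2$ by (\ref{alpha}). Hence
\begin{equation}
\cI(d/2)=1,\qquad\cI'(d/2)=\alpha-1\qquad\text{if }\lambda=\lambda_c. \label{atcrit}
\end{equation}

\begin{lemma}\label{ld}
\begin{itemize}
\item[(i)] For all $a\ge0$ and all unit vectors $e\ge0$ of $L^2(\X)$,
\[
\bM\big(\langle e,Y_I\rangle\ge a\sqrt\ell\big)\le b^dN^{-(1+o(1))\cE(a)},
\]
where $o(1)$ does not depend on $a$ or $e$.
\item[(ii)] For fixed $k$ and $a$ we have
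$\bM(\max_S|Y_S|\ge a\sqrt\ell)\le N^{-\cE(a)+o(1)}$, where $S$ runs over the unions
of at most $k$ slots of $I$.
\item[(iii)] For fixed $a,\delta>0$ and large $N$ there is a unit vector $e$ such that
$\bM(\langle e,Y^Q\rangle\ge a\sqrt\ell)\ge N^{-\cE(a)-\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\cE_N$ be $\cE$ with $g\ell^{2H-1}$ in place of $\lambda$. By monotone
convergence we may assume that $e$ vanishes for small $|J|$. Then, for
$\vartheta\ge0$, the potential
$V(s,x)=\vartheta\sqrt{g\ell}\,\langle e,\psi_{s,x}\rangle$ is bounded and uniformly
continuous. Approximate it by step functions of $s$, and use the Rayleigh-Ritz
formula on each step. This shows that its Feynman-Kac operator has norm on
$L^2(\R^d)$ at most
\[
\exp\Big(\sup_f\int_I\Big[\int V(s,x)f_s(x)^2dx
-\frac12\|\nabla f_s\|_2^2\Big]ds\Big),
\]
with $f$ as in (\ref{kappa}). Set $h_f=\sqrt g\iint\psi_{s,x}f_s(x)^2dxds$. The first
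term in the exponent is at most $\vartheta\sqrt\ell\,|h_f|$. By (\ref{kappa}),
$\frac12\int_I\|\nabla f_s\|_2^2ds\ge\ell\,\cE_N(|h_f|/\sqrt\ell)$. Testing the
operator against $\one_\Box$ on both sides, we get
\begin{equation}
\int e^{\vartheta\sqrt\ell\langle e,Y_I\rangle}d\bM
\le b^dN^{\sup_{a}(\vartheta a-\cE_N(a))}. \label{laplace}
\end{equation}
Since $\cE_N$ is convex, Chebyshev's inequality with $\vartheta=\cE_N'(a)$ gives (i).

(ii) Fix $\delta>0$. By (\ref{split}), the part of $Y_S$ carried by
$\{|J|\le\tau\ell\}$ has squared norm at most $Ck\tau^{2H-1}\ell$. Choose $\tau$ so
that this is at most $\delta^2\ell$. The other part is a barycenter of $0$ and of
the vectors
\[
k\ell\sqrt g\;\one_{\{|J|>\tau\ell\}}\psi_{s,x},\qquad(s,x)\in Q.
\]
After division by $\sqrt\ell$, these vectors are bounded and uniformly continuous in
$(s,x)$, uniformly in $N$. We use Maurey's sampling argument \cite{Pi}. The average
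of $n$ independent samples lies at mean square distance $O(\ell/n)$ from the
barycenter. Fix $n$ large, and round the sampled points to a lattice of small fixed
mesh. We find $(CLb^d)^n=N^{o(1)}$ deterministic vectors $h\ge0$ such that every
$Y_S$ is within $2\delta\sqrt\ell$ of one of them. For that vector,
$\langle h/|h|,Y_I\rangle\ge|Y_S|-4\delta\sqrt\ell$. Now apply (i) and a union
bound, and let $\delta\to0$.

(iii) Dilating a near optimizer of (\ref{kappa}) in time, we find a step function
$(f_s)_{0\le s\le\tau}$ such that
\[
\frac12\int_0^\tau\|\nabla f_s\|_2^2\,ds=\cE(a)+\frac\delta2,\qquad
a_1^2:=\int_0^\tau\!\!\int V(s,x)f_s(x)^2dxds>a^2,
\]
where $V(s,x)=\lambda\int_0^\tau\phi(s-r)R*f_r^2(x)\,dr$. The function $V$ is bounded
and uniformly continuous. Place the origin of space-time at the center of $Q$, and
put
\[
h=\sqrt g\,\one_{\{|J|\le G\}}\int_0^{\tau\ell}\!\!\int\psi_{s,x}f_{s/\ell}(x)^2dxds.
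\]
This vector is supported in the core. By (\ref{split}),
$|h|^2=(a_1^2+o(1))\ell$ and
\[
\langle h,Y^Q\rangle\ge\int_0^{\tau\ell}V(s/\ell,B_s)\,ds-o(\ell).
\]

We recall the Donsker-Varadhan lower bound \cite{DV}. Let $O$ be a ball and
$f\in C_c^\infty(O)$ with $\|f\|_2=1$. The probability that $B$ stays in $O$ up to
time $T$, with normalized occupation measure in a given weak neighborhood of
$f^2dx$, is at least $\exp(-\frac T2\|\nabla f\|_2^2-o(T))$. This is uniform for
starting points in a compact subset of $O$.

Refine the steps of $f$ so that $V$ varies little in time on each. Apply the bound on
the successive steps, with increasing balls. We obtain that, from any point of the
unit ball and with probability at least $N^{-\cE(a)-\delta/2-o(1)}$, the path stays
in a fixed ball during $[0,\tau\ell]$ and $\langle h/|h|,Y^Q\rangle\ge a\sqrt\ell$.
Since $b\gg\sqrt L$, the requirement that it stay in $\Box$ during the rest of $I$
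costs only a constant factor.
\end{proof}

\begin{proposition}\label{tail}
For every $x>0$,
\begin{equation}
E[w;\,w>N^x]\le N^{-\min(x,\cI(x))+o(1)}. \label{upper}
\end{equation}
If $\cI(x)<x$, then
\begin{equation}
E(w-N^x)_+=N^{-\cI(x)+o(1)},\qquad P(w>N^x)=N^{-x-\cI(x)+o(1)}. \label{twosided}
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf P=\bM\otimes P$ be the joint measure of the path and the noise. By the
Cameron-Martin formula,
\begin{equation}
E[wF(w)]=\mathbf P[F(\hat w);\,\text{thick}],\qquad
\hat w=\int_{\rm thick}e^{\langle Y^Q,Y'^Q\rangle}\cW(Y'^Q)\,\bM(dB').
\label{spine}
\end{equation}
Fix $\delta\in(0,1)$, and apply Proposition \ref{kato}(ii) with $\eta=\delta/2$ and
$M>x$. We may discard the exceptional paths. For the other paths, write
$\one_{A_Q}Y_S=a\sqrt\ell\,e$ with a unit vector $e\ge0$, and set
\[
v=a+W(e)/\sqrt\ell,\qquad a'=\langle e,Y'^Q\rangle/\sqrt\ell .
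\]
Given $B$, the variable $W(e)$ is standard normal. So Lemma \ref{ld}(ii) and
(\ref{rate}) give, for each $v_1\ge0$,
\begin{equation}
\mathbf P(v\ge v_1)\le N^{-\cI(\Psi(v_1))+o(1)}. \label{vtail}
\end{equation}
Averaging over the noise orthogonal to $e$, and using (\ref{dom}), we get
\[
E[\hat w\mid B,W(e)]\le\int\exp\Big(\int_IV_{I\setminus S}(r,B'_r)dr\Big)
N^{va'-a'^2/2}\,\bM(dB').
\]
By H\"older's inequality, Lemma \ref{khas} and Lemma \ref{ld}(i), the integral of the
first factor over $\{a'\ge a_1\}$ is at most $2b^dN^{-(1-\delta+o(1))\cE(a_1)}$. We
have $0\le a'\le CL$. Cutting this range into $N^{o(1)}$ intervals of length
$1/\ell$, we find
\[
E[\hat w\mid B,W(e)]\le N^{\Psi_\delta(v)+o(1)},
\]
uniformly for $v\le\Psi^{-1}(x)$. Here $\Psi_\delta$ is defined like $\Psi$ with
$(1-\delta)\cE$ in place of $\cE$, and it vanishes for $v\le0$.

On $\{v\le\Psi^{-1}(x)\}$ we use Markov's inequality conditionally. We then apply
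(\ref{vtail}) along a fine partition of $[0,\Psi^{-1}(x)]$, and let $\delta\to0$.
This yields
\[
E[w;\,w>N^x]\le N^{-\min_{0\le y\le x}(\cI(y)+x-y)+o(1)}.
\]
Since $\cI$ is concave, the minimum is attained at an endpoint. This proves
(\ref{upper}) and the upper bounds in (\ref{twosided}).

For the lower bounds, let $w^0=\int_{\rm thin}\cW(Y^Q)\,d\bM$. By Lemma \ref{khas},
$E[(w^0)^2]\le2b^{2d}$, and so $E(w^0-N^x)_+\le N^{-x+o(1)}$. Take $v>\Psi^{-1}(x)$,
let $a$ be the maximizer in $\Psi(v)$, and let $0<\delta<\Psi(v)-x$. With $e$ as in
Lemma \ref{ld}(iii),
\begin{align*}
E(w+w^0-2N^x)_+&\ge E\big[w+w^0-2N^x;\ W(e)\ge v\sqrt\ell\,\big]\\
&\ge\mathbf P\big(W(e)+\langle e,Y^Q\rangle\ge v\sqrt\ell\,\big)-2N^{x-v^2/2}\\
&\ge N^{\Psi(v)-v^2/2-\delta-o(1)}.
\end{align*}
Let $v\downarrow\Psi^{-1}(x)$. Since $\cI(x)<x$, the contribution of $w^0$ is
negligible, and the first formula in (\ref{twosided}) follows. The second follows
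from (\ref{upper}) and
\[
N^{x+\delta}P(w>N^x)\ge E(w-N^x)_+-E[w;\,w>N^{x+\delta}],
\]
because $\cI$ is strictly increasing.
\end{proof}

\medskip
For $\lambda$ near $\lambda_c$ we have $\cI(\frac d2)<\frac d2$, so that
(\ref{twosided}) gives $\sigma_\eps(\beta)^\alpha=N^{1-\cI(d/2)+o(1)}$. By
(\ref{atcrit}) and monotonicity,
\begin{equation}
\sigma_\eps(a\beta_c(\eps))\to0\ \text{ if }a<1,\qquad
\sigma_\eps(a\beta_c(\eps))\to\infty\ \text{ if }a>1. \label{threshold}
\end{equation}

The estimates above hold only up to factors $N^{o(1)}$. We now remove these factors
from ratios of tail probabilities.

\begin{proposition}\label{regvar}
Let $\lambda=\lambda_c$ and $\pi=P(z>1)$. There exist $M,c>0$ and exponents
$1<q'<\alpha<q<1+\frac2d$ with the following properties.
\begin{itemize}
\item[(i)] $P(z>r)/\pi\to r^{-\alpha}$ for every $r>0$.
\item[(ii)] $\limsup E[z^q;\,z\le\eta]/\pi\le C\eta^c$ for $0<\eta\le1$.
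\item[(iii)] $E[z^{q'};\,1<z\le N^M]\le C\pi$ and $E[w;\,z>N^M]\le N^{-d-10}$.
\end{itemize}
In particular, $\pi\sim\sigma_\eps(\beta)^\alpha\,\vol$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the standard normal distribution function, and set
\[
F(y)=\Phi^{-1}\big(P(\log w\le y)\big).
\]
Let $w_n$ be the conditional expectation of $w$ given the first $n$ coordinates of $W$
in an orthonormal basis. Then $\log w_n$ is a convex function of these coordinates.
Ehrhard's inequality \cite{Eh} states that $\Phi^{-1}$ of the Gaussian measure is
concave under Minkowski combinations of convex sets. Applied to sublevel sets, it
shows that $\Phi^{-1}(P(\log w_n\le y))$ is concave in $y$. Since $w_n\to w$, the
function $F$ is concave on any open interval where it is finite.

By (\ref{twosided}), $\ell^{-1/2}F(\ell x)\to\Psi^{-1}(x)$ for $x$ near $\frac d2$.
These functions are concave and their limit is $C^1$, so their one-sided derivatives
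converge locally uniformly. At $y=\ell x$ we therefore have, by Mills' ratio,
\[
-\frac{d}{dy}\log P(\log w>y)=\frac{\Phi'(F(y))}{1-\Phi(F(y))}F'(y)
\sim F(y)F'(y)\to1+\cI'(x),
\]
uniformly for $x$ near $\frac d2$. By (\ref{atcrit}), this gives (i). It also shows
that for all $\alpha_1<\alpha<\alpha_2$ there is $\delta>0$ such that
\begin{equation}
P(z>r)\le\pi\max(r^{-\alpha_1},r^{-\alpha_2}),\qquad N^{-\delta}\le r\le N^\delta.
\label{potter}
\end{equation}

Outside this range we use (\ref{upper}). Let $\Lambda(x)=x+\min(x,\cI(x))$ and
\[
f_q(x)=q\big(x-\tfrac d2\big)+1+\tfrac d2-\Lambda(x).
\]
The function $f_q$ is convex, $f_q(\frac d2)=0$ and $f_q'(\frac d2)=q-\alpha$. We have
$\pi=N^{-1-d/2+o(1)}$. So for $0<x_1<x_2$, a fine partition of $[x_1,x_2]$ gives
\begin{equation}
E[z^q;\,N^{x_1}<w\le N^{x_2}]/\pi\le N^{\max_{[x_1,x_2]}f_q+o(1)}. \label{ranges}
\end{equation}
By Proposition \ref{kato}(i), $Ew\le N^{-c_0}$ for some $c_0\in(0,1)$. Thus
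\begin{equation}
E[z^q;\,w\le N^{c_0}]/\pi\le N^{(q-2)c_0+1-(q-1)d/2+o(1)}. \label{smallw}
\end{equation}
For $q=1+\frac2d$ the exponent in (\ref{smallw}) is negative. For this $q$ we also
have $f_q(0)=0$, and hence $f_q(c_0)<0$. Choose $q\in(\alpha,1+\frac2d)$ so that both
inequalities persist. Then $f_q<0$ on $[c_0,\frac d2)$. Now (\ref{ranges}),
(\ref{smallw}) and (\ref{potter}) with $\alpha_2<q$ give (ii).

Choose $M$ so that $\min(x,\cI(x))>d+10$ at $x=\frac d2+M$. Then choose
$1<q'<\Lambda'(\frac d2+M)$. We have $q'<\alpha$, and $f_{q'}<0$ on
$(\frac d2,\frac d2+M]$. So (iii) follows from (\ref{upper}), (\ref{ranges}) and
(\ref{potter}) with $\alpha_1>q'$. Finally, (i) and (iii) imply
$E(z-1)_+\sim\pi/(\alpha-1)$.
\end{proof}

\medskip
We shall also need to increase the coupling slightly.

\begin{lemma}\label{stab}
Let $\lambda=\lambda_c$. If $\sigma_\eps(\beta)$ is bounded, then so is
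$\sigma_\eps(\beta\sqrt{1+\ell^{-2}})$.
\end{lemma}

\begin{proof}
Put $\delta=\ell^{-2}$. We realize the new weight as
\[
w_*=\int_{\rm thick}\cW(Y^Q)\,\cW_*(\sqrt\delta\,Y^Q)\,d\bM,
\]
where $\cW_*$ is built from an independent noise $W_*$. Define $\hat w_*$ as in
(\ref{spine}), shifting both noises. By H\"older's inequality,
\[
E[\hat w_*\mid B,W]\le\hat w^{1-\delta}\,\check w^{\delta},\qquad
\check w=\int e^{2\langle Y^Q,Y'^Q\rangle}\cW(Y'^Q)\,\bM(dB').
\]
By Proposition \ref{kato}(ii) and Lemma \ref{ld}(ii), for $B$ outside a set of measure
$N^{-d}$ there is $S$ with $\|V_{I\setminus S}\|_K\le\frac18$ and
$|Y_S|\le C\sqrt\ell$. For such $B$, the Cauchy-Schwarz inequality, Lemma \ref{khas}
and (\ref{laplace}) give $E[\check w\mid B]\le N^C$. So $\check w^\delta\le2$ outside
a set of $\mathbf P$-measure $2N^{-d}$. By Markov's inequality and (\ref{spine}),
\[
E[w_*;\,w_*>N^{d/2}]\le2N^{-d}+2E\big[w\min(1,N^{-d/2}(1+w))\big].
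\]
By Proposition \ref{regvar}, and since $Ew\le1$, the right side is at most
$CN^{d/2}(\pi+N^{-d})\le CN^{d/2}\vol$.
\end{proof}

\section{Chaos expansion over independent cells}

For $i=1,\dots,m$, the $i$th \emph{grid} is the family of cells with
\[
(t_Q,x_Q)\in(L\mathbb Z\times b\mathbb Z^d)+\tfrac im(L,b,\dots,b).
\]
The cells of a grid with the same $t_Q$ form a \emph{row}. We write $Q<Q'$ if
$t_Q<t_{Q'}$. Fix $t>0$, $x$ and $u_0$. Let $A_i$ be the union of all the cores of the
$i$th grid. Let $A_i'$ be the union of those cores whose row is contained, in time, in
$[-Nt,0]$. The conditional expectation of (\ref{Z}) given the noise in $A_i'$ is
\[
Z_i=E^B\Big[u_0(\eps B_0)\prod_Q\cW(Y^Q)\Big].
\]
Here and below, $Q$ runs over the cells that make up $A_i'$. Different cells carry
independent noises.

\begin{proposition}\label{cells}
Suppose that $\beta\sim\beta_c(\eps)$.
\begin{itemize}
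\item[(i)] If $\sigma_\eps(\beta)$ is bounded and $u_0\ge0$, then
$E[Z_i\log_+Z_i]\le C$ for all $i$.
\item[(ii)] If $\sigma_\eps(\beta)\to\sigma\in(0,\infty)$, then for any choice of
$i=i(\eps)$, $Z_i$ converges in law to $U^\sigma_{t,x}$. The convergence is joint for
finitely many triples $(t,x,u_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1. Truncation.} Let $F_Q=\cW(Y^Q)-1$ if $B$ stays in $\Box_Q$ during
$I_Q$, and $F_Q=0$ otherwise. The products $\prod\cW(Y^Q)$ and $\prod(1+F_Q)$ have mean
one for every path. They agree unless the path travels a distance $\ell\sqrt L-1$
within some row, and this has probability at most $CNe^{-c\ell^2}$.

Fix $\eta\in(0,1]$, and write $F_Q=F_Q^0+\dots+F_Q^4$ as follows. The term $F_Q^0$ is
the restriction of $F_Q$ to thin paths. For $r\ge1$, the term $F_Q^r$ is carried by
the thick paths that stay in $\Box_Q$, and for these it equals
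\[
\cW(Y^Q)\one_{\{z_Q\in\mathcal R_r\}}
-E\big[\cW(Y^Q)\one_{\{z_Q\in\mathcal R_r\}}\big].
\]
The ranges are $\mathcal R_1=[0,\eta]$, $\mathcal R_2=(\eta,1]$,
$\mathcal R_3=(1,N^M]$ and $\mathcal R_4=(N^M,\infty)$, with $M$ from Proposition
\ref{regvar}. We call $r$ the \emph{type} of the term. Each $F_Q^r$ is a centered
function of the noise in $A_Q$. Set
\[
\bar Z=E^B\Big[u_0(\eps B_0)\prod_Q(1+F_Q-F_Q^4)\Big].
\]
The factors are nonnegative and independent, with mean one. So the removal of the
terms $F_Q^4$ costs at most $C\sum_QE^BE|F_Q^4|$ in $L^1$. Each row contributes at
most $CE[w;z>N^M]$ to this sum. Hence
\begin{equation}
E|Z_i-\bar Z|\le N^{-5}. \label{trunc}
\end{equation}
For a given path, at most one cell in each row has a factor different from $1$.
Therefore $\bar Z=\sum_{k\ge0}\sum_{\br\in\{0,1,2,3\}^k}X_\br$, where
\[
X_\br=\sum_{Q_1<\dots<Q_k}X_\br(Q_1,\dots,Q_k),\quad
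X_\br(Q_1,\dots,Q_k)=E^B\Big[u_0(\eps B_0)\prod_{j=1}^kF^{r_j}_{Q_j}\Big].
\]

\textbf{Step 2. One term of the expansion.} Let $\nu_Q^r(dy,dy')$ be the image of the
signed measure $N^{-d/2}F_Q^r\,d\bM_Q$ under the two endpoints of the path, and let
$\zeta_Q^r$ be its total variation. By the Markov property,
\begin{equation}
X_\br(Q_1,\dots,Q_k)=\int p_{\tau/N}u_0(\eps y_k')\prod_{j=1}^k
N^{d/2}p_{\tau_j}(y_j-y'_{j-1})\,\nu^{r_j}_{Q_j}(dy_j,dy_j'). \label{markov}
\end{equation}
Here $y_0'=x/\eps$, and $\tau_1,\dots,\tau_k,\tau\ge G$ are the lengths of the
successive components of $[-Nt,0]\setminus\bigcup_jI_{Q_j}$.

For $r\ge1$ we have $\zeta^r\le z\one_{\{z\in\mathcal R_r\}}+E[z;z\in\mathcal R_r]$. So
Proposition \ref{regvar} gives
\begin{equation}
\|\zeta^1\|_q=a_1\vol^{1/q},\qquad\|\zeta^2\|_q\le C\vol^{1/q},\qquad
\|\zeta^3\|_{q'}\le C\vol^{1/q'}, \label{zeta}
\end{equation}
where $\limsup a_1\le C\eta^c$ and $C$ does not depend on $\eta$.

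Let $\Delta(y,y')$ be the density of $N^{d/2}\nu^0_Q$. For a thin path, consider the
potential $V(s,y)=\sqrt g\langle Y^Q,\psi_{s,y}\rangle$. Its Kato norm is at most
$\frac12$, it vanishes within distance $G$ of the endpoints of $I_Q$, and
$\|V\|_{L^1}\le CLG^{2H-1}$ by (\ref{split}). The covariance of $\cW(Y^Q)$ and
$\cW(Y'^Q)$ is $\exp(\int V(s,B'_s)ds)-1$. Hence Lemma \ref{khas} gives
\[
E[\Delta(y,y')^2]\le CmG^{2H-d}\,p_{|I_Q|}(y-y').
\]
By the Cauchy-Schwarz inequality on $\Box_Q^2$,
\begin{equation}
\|\zeta^0\|_2\le N^{-d/2}\big(Cmb^{3d}G^{2H-d}\big)^{1/2}
\le\ell^CG^{H+d/4}N^{-d/2}. \label{zeta0}
\end{equation}

We next bound the heat kernels. Set $\by_Q=(t_Q/N,\eps x_Q)$. Let $Q_0$ be the cell of
the grid with $t_{Q_0}<-Nt\le t_{Q_0}+L$ and $x/\eps\in\Box_{Q_0}$. Fix $\gamma>0$ with
$(d+2\gamma)q<d+2$. For $\by=(s,y)$ with $s>0$, put $\|\by\|=\sqrt s+|y|$ and
\[
\sK(\by)=\|\by\|^{-d-2\gamma}\Big(1+\frac{\ell^{C_1}\sqrt{G/N}}{\|\by\|}\Big),\qquad
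\sG(\by)=s^\gamma\,\sK(\by).
\]
Both functions are zero for $s\le0$. We claim that, if $C_1$ is large, then in
(\ref{markov})
\[
N^{d/2}p_{\tau_j}(y_j-y'_{j-1})\le C\,\sG(\by),\qquad\by=\by_{Q_j}-\by_{Q_{j-1}}.
\]
If $\|\by\|$ exceeds a large multiple of $\eps b$, this follows from
$p_s(y)\le Cs^\gamma(\sqrt s+|y|)^{-d-2\gamma}$. Otherwise we bound the left side by
$(N/G)^{d/2}$, and use $s\ge L/N$ and $b\le\ell^C\sqrt G$. Consequently
\begin{equation}
|X_\br(Q_1,\dots,Q_k)|\le C^{k+1}\prod_{j=1}^k\zeta^{r_j}_{Q_j}\,
\sG(\by_{Q_j}-\by_{Q_{j-1}}). \label{term}
\end{equation}

The increments lie in the set of points $(nL/N,\eps b\,n')$ with $n\ge1$,
$nL/N\le t+1$ and $n'\in\mathbb Z^d$. Summing over this set, we have
\begin{equation}
\Big(\sum\sG^2\Big)^{1/2}\le\ell^C(N/G)^{d/2},\qquad
\vol\sum\sK^p\le C\quad\text{for }1\le p\le q. \label{sums}
\end{equation}
The first bound holds because $\sG\le\ell^C(N/G)^{d/2}(\sqrt n+|n'|)^{-d}$ and $d>2$.
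In the second sum, the $N^{o(1)}$ points with $\|\by\|\le\ell^{C_1}\sqrt{G/N}$
contribute $o(1)$. The other points contribute at most a constant times
$\int_0^{t+2}\int\|\by\|^{-(d+2\gamma)p}dyds$, which is finite since
$d<(d+2\gamma)p<d+2$. Because $d>4H$, (\ref{zeta0}) and (\ref{sums}) give
\[
a_0:=\|\zeta^0\|_2\Big(\sum\sG^2\Big)^{1/2}\le\ell^CG^{H-d/4}\to0.
\]

\textbf{Step 3. Summation.} Let $k_r$ be the number of entries of $\br$ equal to $r$,
and let $n=k-k_0$. We show that
\begin{equation}
\|X_\br\|_{q'}\le C^{k+1}a_0^{k_0}a_1^{k_1}n^{-\gamma n}, \label{chaos}
\end{equation}
with $0^0=1$. By Fatou's lemma it suffices to treat finitely many cells.

As in \cite{BCL}, we first decouple. Enumerate the cells row by row, and group the
terms of $X_\br$ according to $Q_k$. This gives a sum of martingale differences $d_Q$.
Let $d_Q'$ be obtained from $d_Q$ by replacing the noise in $A_Q$ by that of an
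independent copy of $W$. The variables $\frac12(d_Q+d_Q')$, $\frac12(d_Q-d_Q')$, taken
cell after cell, are again martingale differences: for each cell we reveal first the
unordered pair of noises and then its order. Burkholder's inequality for martingale
transforms \cite{Bu} gives $\|\sum d_Q\|_{q'}\le C\|\sum d'_Q\|_{q'}$. Condition on the
new copy and repeat with $Q_{k-1}$, and so on. At the price of a factor $C^k$, we may
thus assume that the $k$ factors are computed from $k$ independent copies of $W$. The
bound (\ref{term}) remains valid.

The inequality of von Bahr and Esseen \cite{BE} states that
$E|\sum\chi_j|^p\le2\sum E|\chi_j|^p$ for independent centered variables and
$1\le p\le2$. Apply it with $p=q'$ to each index of type $3$. Then condition on the
corresponding copies, pass to the exponent $q$ by Jensen's inequality, and apply it to
the indices of types $1$ and $2$. Do the same with the exponent $2$ for the indices of
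type $0$. Writing $(q_0,q_1,q_2,q_3)=(2,q,q,q')$, we obtain from (\ref{term})
\[
\|X_\br\|_{q'}\le C^{k+1}\prod_{j=1}^k\|\zeta^{r_j}\|_{q_{r_j}}\,
\Big\|\prod_{j=1}^k\sG(\by_{Q_j}-\by_{Q_{j-1}})\Big\|_*.
\]
Here $\|\cdot\|_*$ is a mixed sequence norm. It is taken first in the cells of type $0$
with exponent $2$, then in those of types $1$ and $2$ with exponent $q$, and last in
those of type $3$ with exponent $q'$.

If $\|\by\|\ge\|\by'\|$, then $\|\by+\by'\|\le2\|\by\|$. It follows that
\[
\sG(\by)\sG(\by')\le C\,\sG(\by+\by')\big(\sG(\by)+\sG(\by')\big),
\]
and the same holds for $\sK$. So taking the norm of exponent $p$ in one cell removes
that cell from the chain, at the cost of a factor $C(\sum\sG^p)^{1/p}$. For the last
cell of a chain this is immediate.

Remove the cells of type $0$ one at a time. Together with the norms of $\zeta^0$, this
produces $(Ca_0)^{k_0}$. The $n$ remaining time increments add up to at most $t+1$. By
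the arithmetic-geometric mean inequality, we can replace $\sG$ by $\sK$ at the cost of
$((t+1)/n)^{\gamma n}$. Now remove the other cells, and use (\ref{zeta}) and
(\ref{sums}). This proves (\ref{chaos}).

There are $3^n\binom{n+k_0}{k_0}$ sequences $\br$ with given $n$ and $k_0$, and
$\sum_{k_0}\binom{n+k_0}{k_0}(Ca_0)^{k_0}=(1-Ca_0)^{-n-1}$. So the bounds (\ref{chaos})
are summable, uniformly for large $N$. Let $X_k^\eta=\sum_{\br\in\{2,3\}^k}X_\br$. We
conclude that $\|\bar Z\|_{q'}\le C$, and that for every $K$,
\begin{equation}
\limsup_{\eps\to0}E\Big|\bar Z-\sum_{k\le K}X_k^\eta\Big|
\le C\eta^c+\sum_{k>K}C^kk^{-\gamma k}. \label{approx}
\end{equation}

\textbf{Step 4. Proof of (i).} We have
$E[Z_i\log_+Z_i]=\int_0^\infty E[Z_i;Z_i>e^y]\,dy$. By (\ref{trunc}) and the
inequalities of H\"older and Markov, the integrand is at most
$N^{-5}+Ce^{-y(1-1/q')}$. It is also at most $e^{-y}E[Z_i^2]\le Ce^{N^2-y}$. We use the
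first bound for $y\le N^2$ and the second for $y>N^2$.

\textbf{Step 5. Proof of (ii).} The variables $z_Q$ attached to the cells of a grid are
independent. By Proposition \ref{regvar}, the point process
$\sum\delta_{(\by_Q,z_Q)}$ converges in law to a Poisson process with intensity
$\sigma^\alpha\alpha z^{-1-\alpha}dsdydz$, and
\[
\vol^{-1}E[z;\,\eta<z\le N^M]\to\sigma^\alpha\frac{\alpha}{\alpha-1}\eta^{1-\alpha}.
\]
The measure $\nu^2_Q+\nu^3_Q$ is a positive measure of mass
$z_Q\one_{\{\eta<z_Q\le N^M\}}$ minus its expectation.

Let $0\le\chi\le1$ be continuous with compact support in $(0,\infty)\times\R^d$. Insert
the factor $\prod_j\chi(\by_{Q_j}-\by_{Q_{j-1}})$ in the sum defining $X_k^\eta$. The
integrand in (\ref{markov}) is then a uniformly continuous function of the macroscopic
variables, and the macroscopic diameter of a cell tends to zero. By the continuous
mapping theorem, the sum converges in law to $\sigma^kU_k^{\eta/\sigma}$ with the same
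factor inserted, after the change $s\mapsto-s$. The convergence is joint in $k$ and in
the triples $(t,x,u_0)$, since all the sums are approximated by functions of the same
point process.

By (\ref{term}) and (\ref{sums}), the insertion changes $X_k^\eta$ in $L^1$ by at most
$C_{k,\eta}\vol\sum(1-\chi)\sK$. The upper limit of this quantity tends to zero as
$\chi\uparrow1$. The corresponding change in $U_k^{\eta/\sigma}$ tends to zero by
dominated convergence. Hence $\sum_{k\le K}X_k^\eta$ converges in law to
$\sum_{k\le K}\sigma^kU_k^{\eta/\sigma}$. We conclude by (\ref{trunc}) and
(\ref{approx}), letting $K\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Limits of the solution}

We can now state and prove the main result. Recall that $\alpha$ and $\beta_c(\eps)$
are given by (\ref{alpha}) and (\ref{crit}), and that $U^\sigma$ is defined in Section
2 for $0\le\sigma\le\infty$.

\begin{theorem}\label{main}
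Let $\frac12<H<1$ and $d>4H$. The effective coupling $\sigma_\eps(\beta)$ of
(\ref{sigma}) is continuous and nondecreasing in $\beta$. As $\eps\downarrow0$,
$\sigma_\eps(a\beta_c(\eps))$ tends to $0$ if $a<1$ and to $\infty$ if $a>1$.

Suppose that $\sigma_\eps(\beta_\eps)\to\sigma\in[0,\infty]$ along a sequence
$\eps\downarrow0$. Then for every $u_0\in C_b(\R^d)$, the finite-dimensional
distributions of $\{u^{\eps,\beta_\eps}_{t,x},\,t>0,\,x\in\R^d\}$ converge along this
sequence to those of $U^\sigma$. If $\sigma=0$, the convergence holds in $L^1$.
\end{theorem}

Statements i), ii) and iii) of the introduction follow from monotonicity, the
intermediate value theorem and the compactness of $[0,\infty]$, respectively. The
remaining ingredient of the proof is that the noise outside the cores can be discarded,
for most grids.

\begin{proposition}\label{memory}
Suppose that $\beta\sim\beta_c(\eps)$ and that $\sigma_\eps(\beta)$ is bounded. Then,
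for each $(t,x,u_0)$,
\[
\frac1m\sum_{i=1}^mE|Z-Z_i|\to0 .
\]
\end{proposition}

\begin{proof}
By linearity we may assume $u_0\ge1$. We apply Lemma \ref{entropy} with
$Y=Y_{[-Nt,0]}$. For $\mu$ we take the probability measure proportional to
$u_0(\eps B_0)$ times the Wiener measure. Its density is bounded. By Lemma
\ref{entropy}(ii), it suffices to prove that
\begin{equation}
D(1)\le\frac1m\sum_{i=1}^mD(\one_{A_i'})+o(1). \label{goal}
\end{equation}

Let $A_0=\{|J|>G\}$. Successive grids are shifted by $G$ in time and by $b/m$ in each
space coordinate. So a point outside $A_0$ belongs to all but at most $n_0=6+3d$ of the
sets $A_1,\dots,A_m$. Define $\delta=O(\ell^{-3})$ by $1+\delta=(m+1)/(m-n_0)$. Then
\[
1\le\frac1{m+1}\Big[(m+1)\one_{A_0}+\sum_{i=1}^m(1+\delta)\one_{A_i}\Big]
\quad\text{on }\X.
\]
By Lemma \ref{entropy}(i),
\begin{equation}
D(1)\le\frac1{m+1}\Big[D\big((m+1)\one_{A_0}\big)
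+\sum_{i=1}^mD\big((1+\delta)\one_{A_i}\big)\Big]. \label{sandwich}
\end{equation}
We pass from (\ref{sandwich}) to (\ref{goal}) in three steps.

\textbf{Step 1. The long intervals.} By Proposition \ref{kato}(iii), we have
$(m+1)\|V^>_{[-Nt,0]}\|_K\le\frac12$ outside an event of probability $N^{-3}$. We always
have $\langle Y,Y'\rangle\le N^2$. Lemmas \ref{entropy}(iii) and \ref{khas} give
$D((m+1)\one_{A_0})\le C$. So the first term of (\ref{sandwich}) tends to zero.

\textbf{Step 2. The incomplete rows.} The vector $Y$ vanishes on $A_i\setminus A'_i$,
except in the rows that contain the times $-Nt$ and $0$. These rows meet $[-Nt,0]$ in
at most two intervals, each of length at most $L$. Let $\mathcal S$ denote the positions
of the path at time $0$ and at the endpoints of these intervals. Given $\mathcal S$, the
pieces of the path are independent Brownian bridges under $\mu$.

Let $Z'_{\mathcal S}$ and $Z''_{\mathcal S}$ be the conditional $\mu$-averages of
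$\cW(\sqrt{1+\delta}\,\one_AY)$, for $A=A_i'$ and for $A=A_i\setminus A_i'$. Then
\[
Z^*:=Z((1+\delta)\one_{A_i})=\int Z'_{\mathcal S}Z''_{\mathcal S}\,d\mu,\qquad
Z':=Z((1+\delta)\one_{A_i'})=\int Z'_{\mathcal S}\,d\mu.
\]
By Jensen's inequality,
$Z^*\log(Z^*/Z')\le\int Z'_{\mathcal S}Z''_{\mathcal S}\log Z''_{\mathcal S}\,d\mu$.
Since $Z'_{\mathcal S}$ and $Z''_{\mathcal S}$ depend on independent noises, we get
\begin{equation}
D((1+\delta)\one_{A_i})-D((1+\delta)\one_{A'_i})
\le\int E[Z''_{\mathcal S}\log Z''_{\mathcal S}]\,d\mu. \label{chain}
\end{equation}

The right side is the sum of the contributions of the two intervals. Let $I$ be one of
them, let $\tau=|I|$, and let $y,y'$ be the positions of $B$ at its endpoints. Since
$(1+\delta)g\le\bar g$, Lemma \ref{entropy}(iii) and (\ref{dom}) bound its contribution
by
\[
C\,E^B\log\big(p^{V_I}(y,y')/p_\tau(y-y')\big).
\]
The logarithm is always at most $CL^2$. Let $0<\eta\le\frac12$, and let $\mathcal N$ be a
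standard normal vector. By Lemma \ref{khas} and Proposition \ref{kato}(i), the
contribution is at most
\[
C\,E\log\big(1+C\eta\,e^{|\mathcal N|^2/2}\big)+CL^2N^{-c(\eta)}.
\]
Let $N\to\infty$ and then $\eta\to0$. We see that (\ref{chain}) tends to zero, uniformly
in $i$.

\textbf{Step 3. The factor $1+\delta$.} By convexity,
\[
D\big((1+\delta)\one_{A_i'}\big)\le D(\one_{A_i'})
+\delta\ell^2D\big((1+\ell^{-2})\one_{A_i'}\big).
\]
By Lemma \ref{stab}, Proposition \ref{cells}(i) applies to the coupling
$\beta\sqrt{1+\ell^{-2}}$. So the last entropy is bounded uniformly in $i$. Since
$\delta\ell^2\to0$, this completes the proof of (\ref{goal}).
\end{proof}

\medskip
\begin{proof}[Proof of Theorem \ref{main}]
The assertions on $\sigma_\eps$ were proved in Section 4; see (\ref{threshold}).

Let $0<\sigma<\infty$. Then $\beta_\eps\sim\beta_c(\eps)$ by (\ref{threshold}). Given
finitely many points $(t,x)$, Proposition \ref{memory} provides a grid $i=i(\eps)$ such
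that $E|Z-Z_i|\to0$ at all of them. Proposition \ref{cells}(ii) then gives the
convergence.

In the two remaining cases the limit is deterministic. So it suffices to consider one
point, and we may assume $u_0\ge0$. For $0<\sigma'<\infty$, choose $\beta'_\eps$ with
$\sigma_\eps(\beta_\eps')=\sigma'$.

If $\sigma=0$, then $\beta_\eps\le\beta'_\eps$ eventually. By (\ref{order}) and the case
already proved,
\begin{align*}
\limsup E|u^{\eps,\beta_\eps}_{t,x}-p_tu_0(x)|
&=2\limsup E\big(p_tu_0(x)-u^{\eps,\beta_\eps}_{t,x}\big)_+\\
&\le2E\big(p_tu_0(x)-U^{\sigma'}_{t,x}\big)_+.
\end{align*}
If $\sigma=\infty$, then $\beta_\eps\ge\beta'_\eps$ eventually, and in the same way
\[
\limsup E\min(u^{\eps,\beta_\eps}_{t,x},1)\le E\min(U^{\sigma'}_{t,x},1).
\]
We conclude by Lemma \ref{ends}, letting $\sigma'\to0$ in the first case and
$\sigma'\to\infty$ in the second.
\end{proof}

\medskip
The strict inequality $d>4H$ is needed in the choice of $\theta$ in Proposition
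\ref{kato} and in the convergence $a_0\to0$. For $d=3$ and $H=\frac34$, all scales
contribute equally to the mean of (\ref{ilt}), and our argument does not allow us to
discard the long intervals. We leave that case open.

\end{document}
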